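\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\hh}{\mathsf h}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{From Nonlinear Growth Models with Weak Noise to the\\ KPZ Fixed Point in $1+1$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an interface on $\Z$ whose height is updated by a general smooth symmetric rule applied to the two neighbouring heights, plus i.i.d.\ noise of strength $\beta$ with exponential tails. In general such a model has no exact formula, no known invariant measure and no Cole--Hopf transform. It is known to converge to the KPZ equation after $n\asymp\beta^{-4}$ steps. We show that, if the rule has a nonzero quadratic term, the height after $n$ steps converges in finite dimensional distributions to the KPZ fixed point whenever $n^{-1/4}(\log n)^A\le\beta\le(\log n)^{-A}$, where $A$ is an absolute constant. In particular, for $\beta=n^{-\alpha}$ and every $0<\alpha<1/4$, an initially flat interface has Tracy--Widom GOE fluctuations of size $n^{(1-4\alpha)/3}$. The proof treats a Fredholm series term by term and reduces every term to the first.

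\noindent{\bf Key words}: random growth, KPZ universality, intermediate disorder, Tracy--Widom distribution, Stein's method, Fredholm determinant

\noindent{\bf 2020 MR Subject Classification}: 60K35, 60F05, 82C24.
\end{abstract}

\section{Introduction}

This paper is about the long time fluctuations of an interface that grows by a nonlinear local rule and is perturbed by independent noise. Let $\omega(t,x)$ be i.i.d.\ variables with mean zero, variance one and $\E e^{c|\omega|}<\infty$ for some $c>0$. Given $\beta>0$ and an initial profile, the heights at the sites with $t+x$ even evolve by
\begin{equation}\label{model}
\hh(t+1,x)=\psi\big(\hh(t,x-1),\hh(t,x+1)\big)+\beta\omega(t+1,x).
\end{equation}
We ask that $\psi$ be symmetric and commute with the addition of constants. This means that
$$
\psi(a,b)=\frac{a+b}2+\phi\Big(\frac{b-a}2\Big)
$$
with $\phi$ even. We assume that $\phi$ is $C^4$ near $0$ and that $\phi''(0)\ne0$. Replacing $\hh$ by $\phi''(0)(\hh-t\phi(0))$, which multiplies the noise by $\phi''(0)$, we take $\phi(0)=0$ and $\phi''(0)=1$. If $\phi=\log\cosh$, then $e^{\hh}$ solves a linear recursion and is the partition function of a directed polymer. For a general $\phi$ there is no such linearization.

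Kardar, Parisi and Zhang \cite{KPZ} predicted that neither the higher order terms of $\phi$ nor the law of the noise affects the limiting fluctuations. In its present form the conjecture says that the rescaled height converges to the KPZ fixed point of Matetski, Quastel and Remenik \cite{MQR}. When $\beta$ is small, the nonlinearity is first felt after about $\beta^{-4}$ steps. On that time scale the limit is the KPZ equation. This was proved for polymers by Alberts, Khanin and Quastel \cite{AKQ}, for \eqref{model} by Adhikari and Chatterjee \cite{AC}, and for continuum models by Hairer and Quastel \cite{HQ}. The KPZ equation in turn converges to the fixed point \cite{QS,V}, but combining the two limits only covers sequences for which $n\beta^4$ diverges at an unspecified slow rate.

The fixed point is expected for all $\beta=n^{-\alpha}$ with $0\le\alpha<1/4$. For the point-to-point polymer, comparison with the solvable log-gamma model gives Tracy--Widom fluctuations under moment matching \cite{KQ}, and for general weights when $\alpha>1/5$ \cite{Ran} and then $\alpha>2/17$ \cite{Ag}. For a general rule we know of no such result at any $\alpha<1/4$. One obstacle is that $\phi-\log\cosh$ contributes a random term of order $\beta^4$ at each step. Its total $n\beta^4$ is the cube of the expected fluctuation.

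We prove the conjecture for all these rules and all $0<\alpha<1/4$. More generally, let $\beta=\beta_n$ satisfy
\begin{equation}\label{range}
n^{-1/4}(\log n)^A\le\beta\le(\log n)^{-A},
\end{equation}
where $A$ is a large absolute constant. Thus $n$ may be as large as $\exp(\beta^{-1/A})$. Put
$$
\sigma=(2\beta^4n)^{1/3},\qquad r=(2\beta n)^{2/3}.
$$
Suppose that $\sigma^{-1}\hh(0,r\,\cdot)$ approximates a continuous function $f$ of at most linear growth. Then, for constants $v_n$ that do not depend on $f$,
\begin{equation}\label{main}
\frac{\hh(n,rx)-nv_n}{\sigma}\Longrightarrow\mathfrak h(1,x;f)
\end{equation}
in finite dimensional distributions, where $\mathfrak h(\cdot,\cdot;f)$ is the KPZ fixed point started from $f$. The precise statement is Theorem \ref{final}. For $\hh(0,\cdot)=0$ it gives
$$
\PP\big(\hh(n,0)\le nv_n+\sigma z\big)\longrightarrow F_{\rm GOE}(4^{1/3}z).
$$
We do not reach a fixed $\beta>0$, and we do not treat narrow wedge initial data.

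The proof treats a series term by term under a uniform bound, as in Rang's work \cite{Rang} on polymers with long spatial memory, which develops the method of \cite{AKQ}. Rang passes to a modified partition function and expands it in multilinear terms. He identifies the first order term directly. He then reaches order $k$ through the product formula for multiple integrals, by evaluating the contributions in which several factors use the same piece of noise. A uniform bound allows the series to be summed.

The chaos series has no useful bound once $n\beta^4\to\infty$, so we work with another series. The distribution functions of the fixed point started from $h$ are Fredholm determinants. Their terms are linear in the minors
$$
\det\big[H_h(a_p,b_q)\big]_{p,q\le m}
$$
of a Brownian hitting functional $H_h$. We cut time into short blocks and replace each block by a kernel $K$ of finite range. For a block of rescaled length $\delta$ we prove
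$$
\E H_{hK}(a,b)\approx e^{\delta(a^3+b^3)/3}H_h(a,b),\qquad
\E\det[H_{hK}]\approx\det[\E H_{hK}],
$$
with errors $o(\delta)$. The second relation reduces order $m$ to order one. It holds because one strip of noise changes the matrix by an almost rank one term, so two factors that use the same strip nearly cancel.

The first relation follows from the approximate invariance of Brownian motion under \eqref{model}. To prove this invariance we establish the expectation of the Gaussian product formula, that is, Stein's identity, for the increments of $\hh$. We shift the rows of noise one site at a time. The contraction term is then carried by the first meeting of two characteristics. A first meeting happens at most once, so the error does not grow with time.

Several other ingredients have earlier sources. Gu and Quastel \cite{GQ} used Stein's method and a cancellation for two polymer paths to show that Brownian motion is invariant for the KPZ equation. Proposition \ref{ibp} is a counterpart that needs neither Gaussian noise nor a polymer. Rank one perturbations were used in \cite{NQR1} to solve the Kolmogorov equation for TASEP. The first order relation is an approximate version of the identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen \cite{Rains,EJS}. Identifying the fixed point by Brownian test data is in the spirit of \cite{V}. The smoothing of maxima in Proposition \ref{inv} is as in \cite{CCK}, and the comparison of slopes in Section 5 follows an idea used in \cite{BCS}.

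The paper is arranged as follows. Section 2 fixes the notation and proves the Gaussian approximation. Section 3 recalls the fixed point and studies its Fredholm expansion. Section 4 states and proves the convergence, first for the modified evolution and then for the height function. It uses a localization estimate, which is proved in Section 5.

\section{Some notations and a Gaussian approximation}

\subsection{Notations and first estimates}

Throughout, $n$ is even, \eqref{range} holds and $\ell=\log n$. We write $X\lesssim Y$ or $X=\tO(Y)$ if $|X|\le\ell^CY$ for large $n$, with an absolute exponent $C$. How large $n$ must be may depend on all fixed parameters. Only finitely many such exponents occur. The constant $A$ is chosen after them, so that $\tO(\beta^{1/64})$ and $\tO(\sigma^{-1/4})$ tend to zero.

A quantity is \emph{negligible} if it is $O(e^{-c\ell^4})$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Times are at most $2n^4$. Statements about all sites, and the supremum norm $\|\cdot\|$, refer to the sites $|x|\le n^6$ and the sites on which they depend. Union bounds over polynomially many events are used without comment.

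We make two modifications. First, $\omega$ is replaced by $\omega1_{\{|\omega|\le\ell^2\}}$, which changes its mean and variance by $O(e^{-c\ell^2})$. Second, we multiply $\phi-\log\cosh$ by a smooth even cutoff on the scale $\sqrt\beta$. Then $\phi$ is unchanged on $[-\sqrt\beta,\sqrt\beta]$, equals $\log\cosh$ outside $[-2\sqrt\beta,2\sqrt\beta]$, and satisfies
\begin{equation}\label{phi}
|\phi(u)-\log\cosh u|\le Cu^4,\qquad|\phi'|<1,\qquad\phi''=(1+O(\beta))(1-\phi'^2).
\end{equation}
Both modifications are removed in Section 4.3. Now $\psi$ is increasing and convex, and it extends continuously to $[-\infty,\infty)^2$.

We number the rows $\omega_s$ of noise backwards from the final time. A \emph{profile at level $s$} is a function on $s+2\Z$, and its \emph{increments} are the differences between consecutive values. Given a profile $f$ at level $t$, put
$$
g_t=f,\qquad g_s=\beta\omega_s+\Psi g_{s+1},\qquad\Psi p(y)=\psi(p(y-1),p(y+1)),\qquad P_tf=g_0.
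$$
Thus $\hh(n,\cdot)$ has the law of $P_n\hh(0,\cdot)$. The map $P_t$ is monotone and commutes with constants, so it is $1$-Lipschitz for $\|\cdot\|$. Let $P_t^\rho f(x)$ be the value at $x$ when every profile is reset to $-\infty$ outside $[x-\rho,x+\rho]$. Let $\log Z_t(x,y)$ and $\log Z^\rho_t(x,y)$ be $P_tf(x)$ and $P^\rho_tf(x)$ for the profile $f$ equal to $0$ at $y$ and $-\infty$ elsewhere.

Finally, $f_\theta$ is a two-sided Brownian motion with $f_\theta(0)=0$, drift $\theta$ and variance $2\beta^2$ per unit length, independent of $\omega$. We always assume $|\theta|\le\beta^{3/2}$.

\begin{lemma}
For every profile $f$,
\begin{gather}
P_tf(x)=\log\sum_yZ_t(x,y)e^{f(y)}+\tO(\beta),\label{lin}\\
e^{P_tf(x)/2}\le e^{P_t^\rho f(x)/2}+\sum_{s\le t}\ \sum_{|y-x|>\rho}\big(Z_s(x,y)e^{g_s(y)}\big)^{1/2}.\label{exit}
\end{gather}
Formula \eqref{lin} also holds for $P_t^\rho$ and $Z_t^\rho$.
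\end{lemma}

\begin{proof}
For $\lambda>0$, the function $(X,Y)\mapsto\exp\lambda\psi(\lambda^{-1}\log X,\lambda^{-1}\log Y)$ is increasing and homogeneous of degree one. Its second derivative in $X$ has the sign of $\phi''-\lambda(1-\phi'^2)$. By \eqref{phi} it is subadditive for $\lambda\le1-C\beta$ and superadditive for $\lambda\ge1+C\beta$. These properties pass to $e^{\lambda f}\mapsto e^{\lambda P_tf}$, and likewise to $P_t^\rho$. So $P_tf(x)$ lies between the values of $\lambda^{-1}\log\sum_y(Z_t(x,y)e^{f(y)})^\lambda$ at $\lambda=1\pm C\beta$. The sum has at most $t+1$ nonzero terms, which gives \eqref{lin}. For \eqref{exit}, carry out the resetting at the levels $t,t-1,\dots$ in turn, and use subadditivity with $\lambda=1/2$ each time.
\end{proof}

\begin{lemma}\label{grad}
Let $f$ have increments at most $\ell^5\beta$ in absolute value, or let $f=f_\theta$. With probability at least $1-e^{-\ell^7}$, all increments of all the $g_s$ are at most $\eta:=\ell^8\beta$ in absolute value.
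\end{lemma}

\begin{proof}
The second case reduces to the first by Gaussian tails. Let $\M$ be the map $\Psi$ for $\phi=\log\cosh$, and put $\mathsf d(p)=\sup_y|\tanh\frac12(p(y+1)-p(y-1))|$. Then $\mathsf d(\M p)\le\mathsf d(p)$. We claim that
\begin{equation}\label{ent}
\|p-q\|\le a\quad\Longrightarrow\quad\mathsf d(\M^{m-1}p)\le\mathsf d(q)+C\sqrt{\min(a,a^2)/m}.
\end{equation}
Let $Q_p$ and $Q_q$ be the laws of an $m$-step simple random walk from $y$, weighted by $e^p$ and $e^q$ at its endpoint. Their relative entropy is at most $C\min(a,a^2)$. Under $Q_q$ the displacement is a drift, bounded by $m\,\mathsf d(q)$, plus a martingale with bounded steps. By Azuma's bound and the entropy inequality, the $Q_p$-mean of this martingale is $O(\sqrt{m\min(a,a^2)})$. Under $Q_p$ the steps are exchangeable, and the first has mean $\tanh\frac12(\M^{m-1}p(y+1)-\M^{m-1}p(y-1))$. This proves \eqref{ent}.

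Start from $g_{s+m}$ and run $m$ steps with the noise but with $\M$ in place of $\Psi$. By Jensen's inequality, the conditional mean of the result is within $\beta^2m$ of $\M^mg_{s+m}$. One row changes the result by at most $2\beta\ell^2$. So, outside an event of probability $e^{-c\ell^8}$, it is within $\ell^6\beta\sqrt m+\beta^2m$ of $\M^mg_{s+m}$ for all $s$, $m$ and all sites.

Work outside that event, and suppose the lemma holds at the levels above $s$. By \eqref{phi}, $\|g_{s'}-\M^mg_{s'+m}\|\le\ell^6\beta\sqrt m+2\beta^2m$ for $s'\ge s$. Hence \eqref{ent} gives
$$
\mathsf d(\M^{m-1}g_{s'})\le\mathsf d(\M^{2m-1}g_{s'+2m-1})+C\ell^6\beta.
$$
If $s'+2m-1>t$, we compare with $\M^{t-s'}f$ instead, and the first term on the right becomes $\mathsf d(f)$. Start from $(s',m)=(s,1)$ and iterate $O(\ell)$ times. We get $\mathsf d(g_s)\le C\ell^7\beta$, which closes the induction.
\end{proof}

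Let $p$ be a finite profile at level $s$, and let $p_j$, $j\le s$, be the profiles it generates. The \emph{characteristic} from $x$ is the Markov chain that starts at $x$ on level $0$ and steps from $y$ on level $j$ to $y\pm1$ with probability
$$
\tfrac12(1\pm\phi'(u)),\qquad u=\tfrac12\big(p_{j+1}(y+1)-p_{j+1}(y-1)\big).
$$
By the chain rule, its law at level $s$ is the gradient of $p\mapsto P_sp(x)$.

\begin{lemma}\label{stab}
Fix the noise. Suppose that all $p_j$ have increments at most $\eta$ and that $\|p'-p\|\le C\eta$. Let $Q$ and $Q'$ be the laws of two independent characteristics from given points, for $p$ and for $p'$. Then for every event $E$,
$$
Q'(E)=(1+\tO(\beta))Q(E)+O(e^{-\ell^6}).
$$
\end{lemma}

\begin{proof}
Put $d_j=p'_j-p_j$, so $\|d_j\|\le C\eta$. Let $\bar Q$ be the law of the chain $\gamma$ in which $\phi'(u)$ is replaced by the slope of $\phi$ between the two values of $u$. Under $\bar Q$, $d_j(\gamma_j)$ is a martingale. The conditional variance of its next step is comparable to $\Delta_j^2$, where $\Delta_j=d_{j+1}(\gamma_j+1)-d_{j+1}(\gamma_j-1)$. So the conditional expectation of $\sum_{i\ge j}\Delta_i^2$ is always at most $C\eta^2$. Khasminskii's lemma then bounds the mean of $\exp(c\eta^{-2}\sum_j\Delta_j^2)$ by $2$.

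The logarithm $Y$ of the density of either characteristic with respect to $\bar Q$ is a sum of terms $O(|\Delta_j|)$ with conditional means $O(\Delta_j^2)$. By the exponential supermartingale and the Cauchy--Schwarz inequality, $e^{c|Y|/\eta}$ has bounded $\bar Q$-mean. Hence $|Y|\le\ell^7\eta$ outside a set of probability $O(e^{-\ell^6})$ for each of the three laws. Apply this to both chains.
\end{proof}

\subsection{The Gaussian approximation}

Let $I$ be the set of even sites in an interval of length $L$, and regard $g=P_tf_\theta$ as an element of $\R^I$. Let $G\in C^2(\R^I)$ be invariant under the addition of constants. Suppose there are functions $\Gamma_x$, with sum $\Gamma$, such that $|G|+\Gamma\le e^{2\ell^4}$ and
\begin{equation}\label{Gam}
|\partial_xG(p')|+\sqrt\beta\sum_{x'}|\partial_x\partial_{x'}G(p')|\le\Gamma_x(p)\qquad\text{if }\|p'-p\|\le\sqrt\beta.
\end{equation}

\begin{prop}\label{ibp}
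For $x_1<x_2$ in $I$, put $I_0=I\cap[x_1,x_2)$ and $X=g(x_2)-g(x_1)-\theta(x_2-x_1)$. Then
\begin{equation}\label{stein}
\E[XG(g)]=4\beta^2\sum_{x\in I_0}\sum_{x'>x}\E\partial_{x'}G(g)
+\tO\Big(\E\big[(\beta^{5/2}L+\beta^2+\beta|X|)\Gamma(g)\big]+e^{-\ell^5}\Big).
\end{equation}
\end{prop}

For $g=f_\theta$ this is Gaussian integration by parts, and it holds with no error.

\begin{proof}
Consider the one-form $\alpha=G(g)\sum_{x\in I_0}dg(x)$ on $\R^I$. Let $\alpha_s$ be its pull-back by $P_s$. It depends only on the rows below $s$, involves finitely many sites, and is invariant under the addition of constants.

The \emph{rightward sweep} from a profile $p$ to a profile $q$ is the polygonal path that changes the values of $p$ into those of $q$ one site at a time, from left to right. The \emph{leftward sweep} uses the opposite order. Let $\I_s(p,q)$ be the average of the integrals of $\alpha_s$ along the two sweeps, and put $\tau p=p(\cdot+2)$. We follow $\E\I_s(g_s,\tau g_s)$ from $s=0$ to $s=t$.

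All identities in law below are used without conditioning. All pathwise estimates are made on the event of Lemma \ref{grad}. Its complement contributes $O(e^{-\ell^5})$, because there are polynomially many terms and each has $L^2$ norm at most $n^Ce^{2\ell^4}$.

\emph{Step 1: small loops.} For a site $z$ of level $s$, put
$$
(e,e')=(1_{\{z-2\}},1_{\{z\}})\ \text{ if }s<t,\qquad(e,e')=(1_{\{z\}},1_{(z,\infty)})\ \text{ if }s=t.
$$
Run independent characteristics for $g_s$ from $x$ and $x'$. Let $W_{s,z}(x,x')$ be the probability that they have not met up to level $s$, and that the left one is then in the support of $e$ and the right one in that of $e'$. By the Karlin--McGregor formula \cite{KM}, the value of $d\alpha_s(e,e')$ at $g_s$ is
$$
V_{s,z}=\sum_{x\in I_0}\sum_{x'\in I}\sgn(x-x')W_{s,z}(x,x')\,\partial_{x'}G(g).
$$
Neighbouring chains meet at the next step with probability $\frac14+O(\eta)$. Decomposing according to the first meeting, we obtain
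\begin{equation}\label{meet}
\frac14\sum_{s<t}\sum_zW_{s,z}(x,x')+\sum_zW_{t,z}(x,x')=1+O(\eta),\qquad x\ne x'.
\end{equation}
Put $\bar V_{s,z}=\sum_{x,x'}W_{s,z}(x,x')\Gamma_{x'}(g)$. Then $\sum_{s,z}\bar V_{s,z}\le CL\Gamma(g)$.

By Lemma \ref{stab} and \eqref{Gam}, $d\alpha_s(e,e')=V_{s,z}+\tO(\sqrt\beta\,\bar V_{s,z})$ at every profile within $C\eta$ of $g_s$, up to an error $e^{-\ell^6/2}$ that we omit. Consider a simple loop in this neighbourhood that lies in a plane parallel to $e,e'$. Let $\mathsf a$ be its signed area, counted positively for counterclockwise loops. By Stokes' theorem,
\begin{equation}\label{loop}
\oint\alpha_s=\mathsf aV_{s,z}+\tO(\beta^{5/2}\bar V_{s,z}).
\end{equation}
These errors sum to an error allowed in \eqref{stein}. We write $\simeq$ for equality up to such errors.

Suppose $\mathsf a$ is a function of two variables of row $s$, or of two increments of $f_\theta$ when $s=t$. Resampling them moves $g_s$ by $O(\eta)$, so it changes $V_{s,z}$ by $\tO(\sqrt\beta\,\bar V_{s,z})$. Hence $\E\oint\alpha_s\simeq\E\mathsf a\,\E V_{s,z}$. The same holds if $\mathsf a$ is independent of everything else.

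\emph{Step 2: the deterministic rule.} Let $s<t$, $\xi=\beta\omega_s$ and $p=\Psi g_{s+1}$, so that $g_s=\xi+p$. We show that
\begin{equation}\label{rule}
\I_{s+1}(g_{s+1},\tau g_{s+1})\simeq\I_s(\xi+p,\xi+\tau p).
\end{equation}
In either sweep on the left side, the move at $z$ has size $d=g_{s+1}(z+2)-g_{s+1}(z)$. Its image at level $s$ is a curve in the plane of the sites $z-1,z+1$, with velocity $(\frac12,\frac12)+O(\eta)$. Replace this curve by two segments parallel to the axes. Move the site $z-1$ first in the rightward sweep, and the site $z+1$ first in the leftward sweep. Each site is now moved twice in succession along one line, so the new paths give the right side of \eqref{rule}. The two replacements at $z$ enclose signed areas $\frac18d^2+O(\eta^3)$ and $-\frac18d^2+O(\eta^3)$. They cancel by \eqref{loop}.

\emph{Step 3: the noise.} We show that
\begin{equation}\label{noise}
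\E\I_s(\xi+p,\tau\xi+\tau p)-\E\I_s(\xi+p,\xi+\tau p)\simeq-\frac{\beta^2}2\sum_z\E V_{s,z}.
\end{equation}
Condition on $p$ and $\alpha_s$, which are independent of $\xi$. Compare the moves at $z$ in the two terms. The values at the other sites have the same law in both, and on the line of the move $\alpha_s$ has a primitive.

In the leftward sweeps, the site $z$ goes from $\xi(z)+p(z)$ to $\xi(z+2)+p(z+2)$ in the first term, and to $\xi(z)+p(z+2)$ in the second. In each case these noise variables occur at no other site. So the two expectations are equal.

In the rightward sweep of the first term, relabel the noise so that the other sites agree with the second term. The site $z$ then goes from $\xi(z-2)+p(z)$ to $\xi(z+2)+p(z+2)$. So the difference of the two terms consists of two moves of this site:
$$
\xi(z-2)+p(z)\to\xi(z)+p(z),\qquad\xi(z)+p(z+2)\to\xi(z+2)+p(z+2).
$$
Group the first move at $z$ with the second move at $z-2$. They lie in the same plane of the sites $z-2,z$. Subtract $p(z)$ from both coordinates and write $(a,b)=(\xi(z-2),\xi(z))$. The moves become $(a,a)\to(a,b)$ and $(a,b)\to(b,b)$.

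Since $a$ and $b$ are exchangeable, we may replace the former by $(b,b)\to(b,a)$. We may also add the segment $(b,a)\to(a,b)$, whose integral has mean zero. The result is a clockwise triangle of area $\frac12(a-b)^2$, and this area has mean $\beta^2+O(\beta^3)$. Step 1 and averaging over the two sweeps give \eqref{noise}.

\emph{Step 4: level $t$.} Let $\zeta,\zeta_1,\zeta_2$ be independent copies of an increment of $f_\theta$. Then $\E\zeta=2\theta$ and $\E\zeta^2=4\beta^2+O(\beta^3)$. We identify paths that differ by an additive constant, and show that
\begin{equation}\label{top}
\E\I_t(f_\theta,\tau f_\theta)\simeq\theta(x_2-x_1)\E G(g)-2\beta^2\sum_z\E V_{t,z}.
\end{equation}

In the leftward sweep, the move at $z$ has the law of the segment from $f_\theta+\zeta e'$ to $f_\theta+\zeta(e+e')$. Join its ends to $f_\theta$ to form a clockwise triangle of area $\zeta^2/2$. Its mean integral is therefore $\simeq U_z-U_{z+2}-2\beta^2\E V_{t,z}$, where $U_z$ is the mean integral from $f_\theta$ to $f_\theta+\zeta1_{[z,\infty)}$. Far to the right $U_z=0$. Far to the left the segment adds a constant, so $U_z=2\theta|I_0|\E G(g)$. Summing over $z$ gives the right side of \eqref{top}.

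For the rightward sweep, let $f^\circ$ be $f_\theta$ with the two increments next to $z$ set to zero, and write $(c,c')$ for $f^\circ+ce+c'e'$. The move at $z$ has the law of $(0,\zeta)\to(\zeta,\zeta)$. Up to a triangle as before, this is $(0,\zeta)\to(0,0)\to(\zeta,\zeta)$. That path has the same mean integral as $(0,\zeta_2)\to(0,0)\to(\zeta_1,\zeta_1)$. Up to a parallelogram of mean area $O(\beta^3)$, the latter is
$$
(0,\zeta_2)\to(\zeta_1,\zeta_1+\zeta_2)\to(\zeta_1,\zeta_1).
$$
The middle vertex is a copy of $f_\theta$, to which we apply Step 1. The mean integral along the last path is $U'_z-U'_{z+2}$. Here $U'_z$ corresponds to switching on the increment between $z-2$ and $z$ by raising the sites $y\ge z$. It has the same limits as $U_z$, so \eqref{top} follows.

\emph{Step 5: level $0$.} Put $u=\tau g-g$. During the move at $x$, the profile is $g+u1_{(-\infty,x)}$ in one sweep and $g+u1_{(x,\infty)}$ in the other, apart from $O(\eta)$ at $x$ itself. By Taylor's formula and \eqref{Gam},
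$$
\I_0(g,\tau g)=(g(x_2)-g(x_1))\Big(G(g)+\frac12\sum_{x'}u(x')\partial_{x'}G(g)\Big)+\tO\big((\beta^2+\beta^{5/2}L)\Gamma(g)\big).
$$
The term with the sum is $\tO((\beta|X|+\beta^{5/2}L)\Gamma(g))$. Now add \eqref{rule}--\eqref{top} and use \eqref{meet}. Up to the error in \eqref{stein},
$$
\E[XG(g)]=2\beta^2\sum_{x\in I_0}\sum_{x'}\sgn(x'-x)\E\partial_{x'}G(g).
$$
Since $\sum_{x'}\partial_{x'}G=0$, this is \eqref{stein}.
\end{proof}

Put $\chi_k(v)=(e^{-v}+e^{-k})^{-1}$. This is $e^v$ smoothly capped at $e^k$, and its first three derivatives are bounded by $C\chi_k$.

\begin{prop}\label{inv}
Let $g=P_tf_\theta$.

{\rm(i)} W.o.p.\ $g$ is \emph{regular}, which means that for all $x,y$,
$$
|g(y)-g(x)-\theta(y-x)|\lesssim\sqrt\beta+\beta\sqrt{|y-x|}.
$$

{\rm(ii)} Let $L\ge1/\beta$ and $\Delta=\beta^{5/4}\sqrt L$. Let $\Phi(p)=\log\sum_{x\in I}e^{h(x)+p(x)}-\sum_{x\in I}\pi(x)p(x)$, where $h\not\equiv-\infty$ and $\pi$ is a probability vector. Then $\E\Phi(g)=\E\Phi(f_\theta)+\tO(\Delta)$. If $0<\lambda\le1$ and $\lambda\Delta\le\beta^{1/8}$, then, up to a negligible term,
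$$
\E\chi_{\ell^3}(\lambda\Phi(g))=(1+\tO(\lambda\Delta))\,\E\chi_{\ell^3}(\lambda\Phi(f_\theta)).
$$
\end{prop}

\begin{proof}
(i) Take $L=x_2-x_1$, $\chi=\chi_{\ell^4}$ and $G=\chi'(\lambda X)$ with $|\lambda|\le\beta^{-1/2}$. We may use $\Gamma=C|\lambda|\chi(\lambda X)$, and $|X|\le\eta L$ on the event of Lemma \ref{grad}. So \eqref{stein} gives
$$
\frac d{d\lambda}\E\chi(\lambda X)\lesssim|\lambda|\beta^2L\,\E\chi(\lambda X)+e^{-\ell^5}.
$$
Hence $\E\chi(\lambda X)\le2$ for $|\lambda|\le\ell^{-C}(\sqrt\beta+\beta\sqrt L)^{-1}$. For such $\lambda$, $\PP(\lambda X\ge\ell^4)\le4e^{-\ell^4}$.

(ii) Replace the first term of $\Phi$ by $\kappa^{-1}\log\sum e^{\kappa(h+p)}$ with $\kappa=\min(1,1/\Delta)$. This changes $\Phi$ by $\tO(\Delta)$. The derivatives of order $j\le3$ of the new term are $\kappa^{j-1}$ times signed sums of products of Gibbs weights. Each weight changes by a bounded factor when $p$ moves by at most one.

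Let $T$ be $\Phi$ or $\chi_{\ell^3}(\lambda\Phi)$. Take an independent copy $f'$ of $f_\theta$, and put
$$
g^v(x)=\theta x+\sqrt v\,(g(x)-\theta x)+\sqrt{1-v}\,(f'(x)-\theta x),\qquad0\le v\le1.
$$
Let $X_x$ and $X'_x$ be the centred differences of $g$ and $f'$ between $\min I$ and $x$. Then
$$
\frac d{dv}\E T(g^v)=\frac12\sum_x\E\Big[\partial_xT(g^v)\Big(\frac{X_x}{\sqrt v}-\frac{X'_x}{\sqrt{1-v}}\Big)\Big].
$$
Apply \eqref{stein} to the first part, given $f'$, and Gaussian integration by parts to the second. The main terms cancel. By (i), w.o.p.\ $\beta^{5/2}L+\beta^2+\beta|X_x|\lesssim\Delta^2$. The functions $\Gamma$ for $G=\partial_xT(g^v)$ sum over $x$ to at most $C\sqrt v\,\kappa$ in the first case. In the second case they sum to at most $C\sqrt v\,\lambda\kappa T(g^v)$, because $\lambda\le\kappa$. So the derivative is $\tO(\Delta)$, respectively $\tO(\lambda\Delta)\E T(g^v)$, plus $v^{-1/2}$ times a negligible term. Integrate in $v$.
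\end{proof}

\section{The KPZ fixed point, hitting functionals and Fredholm expansion}

\subsection{Hitting functionals}

A \emph{wall} is a function $h:\R\to[-\infty,\infty)$ that is finite on a nonempty finite set, its support. A path $\gamma$ \emph{hits} $h$ if $\gamma(x)\le h(x)$ for some $x$. Let $B$ be a two-sided Brownian motion with $B(0)=0$ and variance $2$ per unit length. Let $\W$ be the measure of $u+B$ when $u$ has Lebesgue measure.

For $\re a,\re b>0$, let $\mathsf m_{a,b}$ be the measure on paths over $[x_-,x_+]$ with density
\begin{equation}\label{dens}
e^{a\gamma(x_-)+a^2x_-}\,e^{b\gamma(x_+)-b^2x_+}
\end{equation}
with respect to $\W$. These measures are consistent as the interval grows. Define
$$
H_h(a,b)=\mathsf m_{a,b}(\gamma\text{ hits }h),
$$
which is holomorphic in $(a,b)$. For real $a,b$ and any $x$, the value $\gamma(x)$ has density $e^{(a+b)u+(a^2-b^2)x}$. Given this value, the path is Brownian with drift $2b$ going right and drift $2a$ going left. Therefore
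\begin{align}
(a+b)H_h(a,b)&=\E\exp\Big\{(a+b)\max_y\big(h(y)+B(y)-2by^+-2ay^-\big)\Big\},\label{Hprob}\\
(a+b)H_h(a,b)&\ge\exp\big\{(a+b)(h(x)+(a-b)x)\big\}\quad\text{for all }x.\label{Hlow}
\end{align}

Let $\mathcal D=\{a:\re a>1/2,\ |\re a^2|<5\}$. This connected domain contains $[1,2]$ and the contour $\mathcal C=\{\sqrt{1+u^2}+iu:u\in\R\}$, which we orient upwards. On $\mathcal C$ we have $\re a^3\le C-c|a|^3$.

\begin{lemma}\label{Hbound}
Suppose $h(x)\le M-20|x|$, and let $d$ be the distance from $0$ to the support of $h$. Then $|H_h(a,b)|\le e^{C_M(|a|^2+|b|^2)-d}$ on $\mathcal D^2$.
\end{lemma}

\begin{proof}
Let $1_i$ be the indicator that $\gamma$ hits $h$ in $[i,i+1)$. The indicator of hitting $h$ is
$$
\sum_i1_i-\sum_{i<j}1_i1_j\prod_{i<k<j}(1-1_k).
$$
Integrate the term with indices $i\le j$ using \eqref{dens} on $[i,j+1]$. By the Cauchy--Schwarz inequality, its modulus is at most the product of the $L^2(\W)$ norms of $e^{a\gamma(i)+a^2i}1_i$ and $e^{b\gamma(j+1)-b^2(j+1)}1_j$. If $1_i=1$, then $\gamma(i)$ is at most $M+20-20|i|$ plus the oscillation of $\gamma$ on $[i,i+1]$. So the first norm is at most $e^{C_M|a|^2-5|i|}$. The second is bounded in the same way. Sum over the intervals that meet the support.
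\end{proof}

Fix $x_+$, and let $\gamma$ be a Brownian motion of variance $2$ started from $u$ at time $x_+$. For $T>x_+$ beyond the support of $h$, put
$$
\Phi^+_b(u;h)=\E\big[e^{b\gamma(T)-b^2T};\ \gamma>h\text{ on }(x_+,T]\big].
$$
Define $\Phi^-_a(u;h)$ in the same way to the left of a point $x_-$, with the first factor of \eqref{dens}.

\begin{lemma}\label{ratio}
For $b\in[1,2]$, the functions $\log(\Phi^\pm_b/\Phi^\pm_1)(u;h)$ are $1$-Lipschitz in $(u,h)$ for the supremum norm, among walls with a common support.
\end{lemma}

\begin{proof}
Up to a constant factor, $\Phi^+_b/\Phi^+_1$ is the mean of $e^{(b-1)\gamma(T)}$ for a Brownian motion with drift $2$ conditioned to avoid $h$. The conditioning concerns finitely many times, and the Gaussian kernel is totally positive. By the Holley--Preston inequality \cite{Pr}, the conditioned law increases stochastically with $(u,h)$. So the logarithm of the ratio is nondecreasing in $(u,h)$. It grows by exactly $(b-1)c$ when $c$ is added to both $u$ and $h$. These two properties give the claim. The case of $\Phi^-$ is symmetric.
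\end{proof}

\subsection{The fixed point and its Fredholm expansion}

Let $\LL_s(x,y)=\LL(x,0;y,s)$, where $\LL$ is the directed landscape \cite{DOV}. It is continuous, and $\LL_1(x,y)$ and $\LL_1(y,x)$ have the same law as processes. By \cite[Corollary 10.7]{DOV} there is a finite random $C$ such that
\begin{equation}\label{shape}
\big|\LL_s(x,y)+(x-y)^2/s\big|\le Cs^{1/4}\log^2(2+|x|+|y|),\qquad0<s\le2.
\end{equation}
For a kernel $K$ we write
$$
hK(y)=\sup_x\{h(x)+K(x,y)\},\qquad Kf(x)=\sup_y\{K(x,y)+f(y)\}.
$$
The fixed point $\mathfrak h(s,\cdot;h)$ has the law of $h\LL_s$ \cite{NQR2}.

Fix $y_1<\dots<y_k$ and $z_1,\dots,z_k$, and put $F(h,s)=\PP(h\LL_s(y_i)\le z_i\text{ for all }i)$. We use the formula of \cite{MQR}, in the form given for compactly supported data in \cite[Section 1.1]{QR}. It states that $F(h,s)=\det(I-\mathbf K)$ on $\bigoplus_iL^2(z_i,\infty)$, where for a wall $h$
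\begin{equation}\label{fred}
\begin{split}
\mathbf K_{ij}(z,z')={}&-e^{(y_j-y_i)\partial^2}(z,z')1_{\{i<j\}}\\
&+\frac1{(2\pi\mathrm i)^2}\int_{\mathcal C}\int_{\mathcal C}e^{s(a^3+b^3)/3-y_ia^2+y_jb^2-az-bz'}H_h(a,b)\,da\,db.
\end{split}
\end{equation}
Here we have written the two Airy functions in that formula as integrals over $\mathcal C$.

\begin{prop}\label{series}
Let $h^n$ be random walls and $h_0^n$ deterministic walls, all bounded by $M-20|x|$. Let $s_n\in[0,1]$ be random. Suppose that for every $m$ and all $a_p,b_q\in[1,2]$,
\begin{equation}\label{minors}
\E\det\big[e^{-s_n(a_p^3+b_q^3)/3}H_{h^n}(a_p,b_q)\big]_{p,q\le m}-\det\big[H_{h_0^n}(a_p,b_q)\big]_{p,q\le m}\longrightarrow0.
\end{equation}
Then $\E F(h^n,1+s-s_n)-F(h_0^n,1+s)\to0$ for every $s>0$.
\end{prop}

\begin{proof}
By Lemma \ref{Hbound}, the functions in \eqref{minors} are holomorphic and locally uniformly bounded on $\mathcal D^{2m}$. By Vitali's theorem, \eqref{minors} holds on all of $\mathcal D^{2m}$. Each determinant in the Fredholm series of \eqref{fred} is a linear combination of minors of the integral term, with coefficients that do not depend on the wall or the time. By multilinearity, such a minor is a contour integral of a minor of $H$. All times are at least $s$, so the cubic decay on $\mathcal C$ and Lemma \ref{Hbound} allow dominated convergence in these integrals.

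It remains to dominate the series. The integral term is $O(e^{-z-z'})$. Multiply $\mathbf K_{ij}(z,z')$ by $e^{-\kappa_iz+\kappa_jz'}$ with $\kappa_i=(k-i)/2k$. This changes no determinant and makes the kernel $O(e^{-z/2k})$, uniformly in $n$. Hadamard's inequality gives the domination.
\end{proof}

\section{The convergence of height functions in finite dimensional distributions}

\subsection{The modified evolution}

Put $N=n^4$ and define
$$
\Lambda_t(\theta)=\E P_tf_\theta(0),\qquad\Lambda(\theta)=\Lambda_N(\theta)/N,\qquad v_n=\Lambda(0).
$$
The natural height and slope at time $t$ are $\sigma_t=(2\beta^4t)^{1/3}$ and $\vartheta_t=\beta^2/\sigma_t$. Note that $\sigma_n=\sigma$, $\vartheta_n=\sigma/r$ and $t\vartheta_t^2=\sigma_t/2$. The next result is proved in Section 5, using only Section 2.

\begin{prop}\label{loc}
{\rm(i)} $\Lambda(\theta)-\Lambda(0)=\theta^2/2+\tO\big(\beta^{1/32}(\theta^2+\vartheta_n^2)\big)$.

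{\rm(ii)} Let $t\in[\beta^{-4},n]$ be even. There is $S$ with $\ell^2\sigma_t\le S\lesssim\sigma_t$ such that the following holds with $\rho=4S/\vartheta_t$, for $|\theta|\le\vartheta_t$. First, $\Lambda_t(\theta)=t\Lambda(\theta)+\tO(\beta^{1/4}\sigma_t)$. Second, if $g$ is a copy of $P_sf_\theta$, $0\le s\le N$, independent of $P_t$, then w.o.p.
\begin{equation}\label{local}
\begin{gathered}
\max_y\log Z_t(0,y)\le tv_n+S,\qquad|P_tg(0)-g(0)-tv_n|\le2S,\\
0\le P_tg(0)-P_t^\rho g(0)\le e^{-S/4},\qquad\max_{|y|\le\rho}|g(y)-g(0)|\le5S.
\end{gathered}
\end{equation}
\end{prop}

We now work on the rescaled lattice $(2/r)\Z$ and put
$$
\widehat P_tf(x)=\sigma^{-1}\big(P_t[\sigma f(\cdot/r)](rx)-tv_n\big).
$$
In these units $f_{v\vartheta_n}$ becomes $B_v(y)=B(y)+vy$. Let
$$
\eps=\max(\beta^{1/32},\sigma^{-1/4}),\qquad R=\ell^2,
$$
so that $\tO(\eps)\to0$. Cut the $n$ rows into consecutive blocks of even lengths $t_1,\dots,t_J$, with $\delta_j=t_j/n\in[\eps^3,2\eps^3]$.

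For a block of length $t$, take $S$ and $\rho$ from Proposition \ref{loc}, and put $\varrho=\rho/r$ and $\mathsf e=10S/\sigma$. Then $\eps^2\le\varrho\lesssim\eps^2$ and $\mathsf e\lesssim\eps$. For $|x-y|\le\varrho$, let $K(x,y)$ be the point of $[-\mathsf e,\mathsf e]$ nearest to
$$
\sigma^{-1}\big(\log Z^\rho_t(rx,ry)-tv_n\big).
$$
Otherwise let $K(x,y)=-\infty$. The function $K(x,\cdot)$ depends only on the noise within distance $\varrho$ of $x$. The blocks give independent kernels $K_1,\dots,K_J$.

Fix distinct points $x_1,\dots,x_d$ and numbers $c_1,\dots,c_d$. Let $h_0$ be the wall with value $c_i$ at the lattice point nearest to $x_i$. Put $h^*=h_0K_1\cdots K_J$. Let $h_j$ be $h_{j-1}K_j$ reset to $-\infty$ outside $[-R,R]$.

\begin{thm}\label{modified}
For every continuous $f$ of at most linear growth,
$$
\max(h^*+f)\Longrightarrow\max_i\{c_i+\LL_1f(x_i)\}.
$$
\end{thm}

The theorem rests on four lemmas, which are proved in the next subsection. In them $K$ is the kernel of a block of length $t=\delta n$.

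\begin{lemma}\label{approx}
Uniformly for bounded $v$, w.o.p.\ $\widehat P_tB_v=KB_v+\tO(\eps^4)$ and $\widehat P_nB_v=K_1\cdots K_JB_v+\tO(\eps)$ at all sites.
\end{lemma}

\begin{lemma}[First order]\label{first}
Fix $a,b>0$. Uniformly over lattice walls $h$ supported in $[-R,R]$,
$$
\E H_{hK}(a,b)=(1+\tO(\eps^4))\,e^{\delta(a^3+b^3)/3}H_h(a,b).
$$
\end{lemma}

\begin{lemma}[Higher orders]\label{higher}
Fix $M$, $m$ and $a_p,b_q\in[1,2]$. Uniformly over lattice walls $h\le M-20|x|$ supported in $[-R,R]$,
$$
\E\det[H_{hK}(a_p,b_q)]_{p,q\le m}=\det[\E H_{hK}(a_p,b_q)]_{p,q\le m}+\tO(\eps^4).
$$
\end{lemma}

\begin{lemma}\label{env}
Fix $v>0$. For $M\ge0$, the bound $h_j(x)\le M-v|x|$ holds for all $j,x$ with probability at least $1-Ce^{-M}$. With probability tending to one, $h_J(x)\le h^*(x)\le\max(h_J(x),-v|x|-R/4)$ for all $x$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{modified}]
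Fix a large $M$. Let $j_*$ be the first $j$ at which $h_j\le M-20|x|$ fails, or $J$ if there is none. For $j\le j_*$ we have $h_{j-1}K_j\le M+1-20|x|$. By Lemma \ref{Hbound} the entries $H(a_p,b_q)$ are then bounded, and the resetting changes them by $O(e^{-R})$. So, by Lemmas \ref{first} and \ref{higher}, the increments of
$$
\det\big[e^{-(\delta_1+\dots+\delta_j)(a_p^3+b_q^3)/3}H_{h_j}(a_p,b_q)\big],\qquad j\le j_*,
$$
have conditional means $\tO(\eps^4)$. Since $J\le\eps^{-3}$, condition \eqref{minors} holds with $h^n=h_{j_*}$ and $s_n=\delta_1+\dots+\delta_{j_*}$.

Apply Proposition \ref{series}. We have $0\le F\le1$ and $\PP(j_*<J)\le Ce^{-M}$. Letting $M\to\infty$ gives $\E F(h_J,s)-F(h_0,1+s)\to0$. Thus, for an independent landscape and each $s>0$,
$$
h_J\LL_s\Longrightarrow\max_i\{c_i+\LL_{1+s}(x_i,\cdot)\}
$$
in finite dimensional distributions.

Add $f$ to both sides, take the maximum over the finite set $s\Z\cap[-1/s,1/s]$, and let $s\to0$. By continuity and \eqref{shape}, the right side tends to the limit in the theorem. Let $v$ exceed the growth rate of $f$. By \eqref{shape}, the maximum on the left is within $o(1)$ of $\max(h_J+f)$, once both are truncated from below at a fixed level. This holds uniformly over $h_J\le M-v|x|$. Lemma \ref{env} supplies this bound and lets us replace $h_J$ by $h^*$.
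\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{approx}]
Let $g$ be as in Proposition \ref{loc} with $\theta=v\vartheta_n$. This is allowed because $\vartheta_n/\vartheta_t\to0$. By \eqref{lin} and \eqref{local}, w.o.p.\ $P_tg(0)-g(0)-tv_n$ is within $2\ell$ of
$$
\max_{|y|\le\rho}\big\{\log Z_t^\rho(0,y)-tv_n+g(y)-g(0)\big\}.
$$
So this maximum is at least $-3S$. No value of $\log Z_t^\rho-tv_n$ exceeds $10S$, and a value that is raised to $-10S$ contributes at most $-5S$. Hence the truncation in the definition of $K$ does not change the maximum. By translation invariance the same holds at all sites. Dividing by $\sigma\ge\eps^{-4}$ gives an error $\tO(\eps^4)$ for one block. The maps $K_j$ are $1$-Lipschitz, so the errors of the $J$ blocks add up to $\tO(\eps)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
We may assume $\max h=0$. Let $\bar p_\pm$ be the average of a profile $p$ over the lattice points in $\pm[R+3,R+4]$, and put
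$$
\Theta_h(p)=\exp\{(a+b)\max(h+p)-a\bar p_--b\bar p_+\}.
$$
We first show that
\begin{equation}\label{Theta}
\E\Theta_h(KB)=(1+\tO(\eps^4))\,\E\Theta_h(B).
\end{equation}
We have $\E\Theta_h(B)\ge1$ by Jensen's inequality, and both variables have second moment at most $e^{CR}$. So replacing the exponential by $\chi_{\ell^3}$ costs at most $e^{CR-\ell^3}$. By Lemma \ref{approx} we may then replace $KB$ by $\widehat P_tB$. We may also replace the maximum by $\sigma^{-1}\log\sum e^{\sigma(h+p)}$. Each change costs a factor $1+\tO(\eps^4)$. Now apply Proposition \ref{inv}(ii) with $\lambda=(a+b)/\sigma$ and $L=2(R+4)r$. Since $\lambda\Delta\lesssim\beta^{1/4}\le\eps^4$, we get \eqref{Theta}.

Let $\widetilde\E$ denote expectation tilted by $e^{-a\bar B_--b\bar B_+}$. Under it $B$ has independent increments. Its drift is $-2b$ on $[0,R+3]$ and goes linearly to $0$ across $[R+3,R+4]$, up to $O(1/r)$. The left side is symmetric, with $a$ in place of $b$. Put $\J=KB-B$. Then
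$$
\Theta_h(KB)=\Theta_{hK}(B)\,e^{-a\bar\J_-}e^{-b\bar\J_+}.
$$
The variables $\max(hK+B)$, $\bar\J_-$ and $\bar\J_+$ use the noise and the increments of $B$ in disjoint intervals. So \eqref{Hprob} and \eqref{Theta} give
\begin{equation}\label{factor}
\E H_{hK}(a,b)\cdot\widetilde\E e^{-a\bar\J_-}\cdot\widetilde\E e^{-b\bar\J_+}=(1+\tO(\eps^4))H_h(a,b).
\end{equation}

We have $|\J(x)|\le\mathsf e+\max_{|y-x|\le\varrho}|B(y)-B(x)|$, and $\J$ has range of dependence $2\varrho$. Hence $\bar\J_+$ has variance $\tO(\eps^4)$ and Gaussian tails on the scale $\tO(\eps)$. It follows that $\log\widetilde\E e^{-b\bar\J_+}=-b\widetilde\E\bar\J_++\tO(\eps^4)$.

Within distance $\varrho$ of $x$ the drift is $v+O(\varrho)$ for some bounded $v$. Making it constant changes $\J(x)$ by $O(\varrho^2)$. By Lemma \ref{approx} and Proposition \ref{loc},
$$
\widetilde\E\J(x)=\sigma^{-1}\big(\Lambda_t(v\vartheta_n)-t\Lambda(0)\big)+\tO(\eps^4)=\frac{\delta v^2}4+\tO(\eps^4).
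$$
Therefore $\widetilde\E\bar\J_+=\frac\delta4\int_0^1(2by)^2dy+\tO(\eps^4)=\delta b^2/3+\tO(\eps^4)$. The same holds for $\bar\J_-$ with $a$. Insert this in \eqref{factor}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{higher}]
Put $\bar h(y)=\max_{|x-y|\le\varrho}h(x)$ on the lattice. For every realization of the noise, $hK$ has the same support as $\bar h$ and is within $\mathsf e$ of it. By Lemma \ref{Hbound}, the matrix $\mathbf H=[H_{hK}(a_p,b_q)]$ is bounded.

Reveal the noise in the strips $[i\varrho,(i+1)\varrho)$ one after another, and let $X_i$ be the martingale differences of $\mathbf H$. Expand the change of the determinant at step $i$. The part linear in $X_i$ has mean zero. Every other part contains a minor of $X_i$ of order at least two. So it suffices to show that the $2\times2$ minors of the $X_i$ sum to $\tO(\eps^4)$ in absolute value.

Strip $i$ affects $hK$ only on $U_i=[(i-2)\varrho,(i+3)\varrho]$. We keep only the $i$ for which $U_i$ meets the support of $\bar h$, and let $y_i$ maximize $\bar h$ on $U_i$. Let $E_i$ be the set of paths that avoid $\bar h-\mathsf e$, hit $\bar h+\mathsf e$ in $U_i$, and oscillate by at most $\ell^3\sqrt\varrho$ on $U_i$. For $\gamma\in E_i$,
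\begin{equation}\label{near}
|\gamma-\bar h(y_i)|\le\mathsf e':=\mathsf e+\ell^3\sqrt\varrho\lesssim\eps\quad\text{on }U_i.
\end{equation}
Put $w_i=\sum_{p,q}\mathsf m_{a_p,b_q}(E_i)$.

\emph{One strip has almost rank one.} Let $k=hK$, and let $k'$ be the wall obtained by resampling strip $i$. Write $U_i=[x_-,x_+]$. By the Markov property,
$$
H_k(a,b)-H_{k'}(a,b)=\int\big(1_{\{\gamma>k'\text{ on }U_i\}}-1_{\{\gamma>k\text{ on }U_i\}}\big)\Phi^-_a(\gamma(x_-);k)\,\Phi^+_b(\gamma(x_+);k)\,\W(d\gamma).
$$
Paths with oscillation above $\ell^3\sqrt\varrho$ on $U_i$ contribute $e^{CR-c\ell^6}$, which is negligible. The other contributing paths satisfy \eqref{near}, and their total absolute contribution is at most $\mathsf m_{a,b}(E_i)$.

By Lemma \ref{ratio}, for these paths the vector $(\Phi^+_{b_q}(\gamma(x_+);k))_q$ is a positive multiple of the deterministic vector $(\Phi^+_{b_q}(\bar h(y_i);\bar h))_q$, up to factors $1+\tO(\eps)$ in the entries. The same holds for $\Phi^-$. Now $X_i$ is a conditional expectation of the difference above. So, up to a negligible term,
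$$
X_i=\int\mathbf u\otimes\mathbf v\,d\nu,\qquad\int|\mathbf u||\mathbf v|\,d|\nu|\le w_i,
$$
for a signed measure $\nu$. Any two of the vectors $\mathbf u$ make an angle $\tO(\eps)$, and so do any two of the vectors $\mathbf v$. The $2\times2$ minors of this matrix are the entries of $\frac12\iint(\mathbf u\wedge\mathbf u')\otimes(\mathbf v\wedge\mathbf v')\,d\nu\,d\nu'$. They are therefore $\tO(\eps^2w_i^2)$. It remains to prove that $\sum_iw_i\lesssim\eps$.

\emph{Counting near hits.} Fix $\mathsf m=\mathsf m_{a_p,b_q}$. Since $H_{\bar h+c}(a,b)=e^{(a+b)c}H_{\bar h}(a,b)$,
$$
\mathsf m\Big(\bigcup_iE_i\Big)\le H_{\bar h+\mathsf e}(a_p,b_q)-H_{\bar h-\mathsf e}(a_p,b_q)\lesssim\eps.
$$
So it is enough to show that, outside a set of negligible measure, a path lies in $\tO(1)$ of the $E_i$.

Condition on $u=\gamma(-R-3)$. The path to the right is then a Brownian motion with positive drift. The paths with $u>\ell^3$ that hit $\bar h+\mathsf e$ have measure at most $\int_{\ell^3}^\infty e^{4u+CR-cu^2/R}du$, which is negligible. The paths with $u\le\ell^3$ have total measure at most $e^{C\ell^3}$.

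Split the indices into $\tO(1)$ residue classes, so that in each class the steps of $\gamma$ between consecutive $y_i$ have standard deviation at least $\ell^4\mathsf e'$. Call a step \emph{near} if $|\gamma(y_i)-\bar h(y_i)|\le\mathsf e'$, and \emph{fatal} if $\gamma(y_i)<\bar h(y_i)-\mathsf e'$. Given the past,
$$
\PP(\text{near})\le2\,\PP(\text{fatal})+e^{-\ell^5}.
$$
Indeed, if $\bar h(y_i)$ is within $\ell^3$ standard deviations of the mean, then a shift by $2\mathsf e'$ changes the Gaussian density there by a factor less than $2$. Otherwise the left side is at most $e^{-\ell^5}$.

It follows that $(3/2)^{\#\text{near steps}}1_{\{\text{no fatal step}\}}$ has mean at most $2$. A path in some $E_i$ has no fatal step, and by \eqref{near} it has a near step for each such $i$. Hence the paths with $u\le\ell^3$ that lie in more than $\ell^4$ sets of one class have measure at most $2e^{C\ell^3}(2/3)^{\ell^4}$. This is negligible.
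\end{proof}

\begin{proof}[Proof of Lemma \ref{env}]
Resetting a wall decreases $H$. So by Lemma \ref{first}, $e^{-C(\delta_1+\dots+\delta_j)}H_{h_j}(a,b)$ is a supermartingale for fixed $a,b>0$. The first claim follows from the maximal inequality and \eqref{Hlow}, with $(a,b)=(v+1,1)$ and $(1,v+1)$.

The value $h^*(x)$ is the largest weight of a lattice path that ends at $x$ and makes one step per block. Apply the first claim with slope $v+1$ and $M=C\ell$, starting from each of the polynomially many reachable space-time points. With probability tending to one, every piece of path that stays within $R$ of its start has weight at most $C\ell-(v+1)|\text{displacement}|$. Take a path that leaves $[-R,R]$, and cut it each time it has moved by more than $R/2$. There are $k\ge1$ complete pieces and one last piece. Its weight is at most $C(k+1)\ell-kR/2-v|x|\le-v|x|-R/4$.
\end{proof}

\subsection{The convergence of the height function}

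We return to the model \eqref{model}, with the original $\phi$ and $\omega$. Positions $rx$ are rounded to the nearest even integer.

\begin{thm}\label{final}
There is an absolute constant $A$ with the following property. Let $\phi$ be even and $C^4$ near $0$, with $\phi(0)=0$ and $\phi''(0)=1$. Let the i.i.d.\ noise have mean zero, variance one and a finite exponential moment of $|\omega|$. Let $n\to\infty$ through even integers, with $\beta=\beta_n$ satisfying \eqref{range}.

Suppose the deterministic initial profiles satisfy $|\hh(0,x+2)-\hh(0,x)|\le\beta\log n$. Suppose also that $f_n(y)=\sigma^{-1}\hh(0,ry)$ converges locally uniformly to a continuous function $f$, with $|f_n(y)|\le C_0(1+|y|)$. Then \eqref{main} holds in finite dimensional distributions. The constants $v_n$ do not depend on the initial profiles.
\end{thm}

\begin{proof}
With probability tending to one, the truncation of $\omega$ changes none of the $O(n^2)$ variables that matter. By Lemma \ref{grad}, the modified evolution then evaluates $\phi$ only where it was not modified. So we may use the model of Section 2.

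For a profile $p$, put
$$
T(p)=\max_i\{c_i+\widehat P_np(x_i)\},\qquad T^*(p)=\max(h^*+p).
$$
Both are $1$-Lipschitz. The functional $T^*$ commutes with finite maxima, and by \eqref{lin} so does $T$, up to $o(1)$. By Lemma \ref{approx}, $T(B_v)-T^*(B_v)\to0$ in probability. This remains true if $B$ is conditioned on a fixed event of positive probability.

Let $C_1=C_0+1$, $M\ge C_1+1$ and $0<\epsilon<1$. Let $\tilde f$ be $f(0)+B$, conditioned to stay within $\epsilon$ of $f$ on $[-M,M]$ and to satisfy $|\tilde f|\le C_1(1+|y|)$. Let $B'$ be another Brownian motion, conditioned on $|B'|\le1+|y|$, and put
$$
f^\circ(y)=B'(y)+(C_1+3)|y|-M.
$$
This is the maximum of two Brownian motions with drift. Hence $T-T^*\to0$ in probability at both $\tilde f$ and $f^\circ$. By Lemma \ref{env}, $T(f^\circ)$ and $T^*(f^\circ)$ are at most $-M/2$, with probability at least $1-Ce^{-M/2}-o(1)$.

Outside $[-M,M]$, $f^\circ$ dominates $f_n$, $f$ and $\tilde f$. So for large $n$ the maxima of these three functions with $f^\circ$ are within $2\epsilon$ of one another everywhere. On the event above it follows that
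$$
\big|\max(T(f_n),-M/2)-\max(T^*(f),-M/2)\big|\le4\epsilon+o(1),
$$
where $o(1)$ tends to zero in probability. Let $\epsilon\to0$ and $M\to\infty$. Theorem \ref{modified} gives $T(f_n)\Rightarrow\max_i\{c_i+\LL_1f(x_i)\}$. The $c_i$ are arbitrary, so the joint distribution function of the $\widehat P_nf_n(x_i)$ converges to that of the $\LL_1f(x_i)$ at its continuity points. By symmetry, $\LL_1f$ has the law of $f\LL_1$, which is that of $\mathfrak h(1,\cdot;f)$.
\end{proof}

\section{Localization}

In this section we prove Proposition \ref{loc}. We use the original units. Put $D(\theta)=\Lambda(\theta)-\Lambda(0)$. This function is even, and it is convex because $P_N$ is convex. An upper bound on $D$ at one scale of slopes localizes the evolution. Localization in turn shows that $D$ is quadratic at the next smaller scale. The first lemma starts this induction.

\begin{lemma}\label{base}
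$D(\theta)=\theta^2/2+\tO(\beta^4)$.
\end{lemma}

\begin{proof}
Start from $g_N=f_\theta$, and let $\M$ be as in Lemma \ref{grad}. By \eqref{phi} and that lemma, w.o.p.
$$
\M^sg_s(0)-\M^{s+1}g_{s+1}(0)=\log\sum_y\nu_s(y)e^{\beta\omega_s(y)}+\tO(\beta^4).
$$
Here $\nu_s$ is the law of an $s$-step simple random walk weighted by $e^{\M g_{s+1}}$ at its endpoint. It is independent of $\omega_s$. The sum has conditional variance at most $C\beta^2\max\nu_s$ and is close to one. So its logarithm has mean $\log\E e^{\beta\omega}+O(\beta^2\E\max\nu_s)$.

By Proposition \ref{inv}(i), w.o.p.\ $\M g_{s+1}(y)-\theta y$ varies by at most one over $\ell^{-C}\beta^{-2}$ consecutive sites. The binomial law tilted by $e^{\theta y}$ loses at most a constant factor when one moves $c\sqrt s$ sites in the direction of its mode. Hence $\max\nu_s\lesssim\beta^2+(s+1)^{-1/2}$. Sum over $s$ and use $\E\M^Nf_\theta(0)=N\log\cosh\theta+O(\beta\sqrt N)$. This gives
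$$
\Lambda(\theta)=\log\E e^{\beta\omega}+\log\cosh\theta+\tO(\beta^4),
$$
and the lemma follows since $\theta^4\le\beta^6$.
\end{proof}

We have $|\Lambda_t(\theta)|\le t/2$. Dividing $N$ by $t\le n$ with remainder therefore gives
\begin{equation}\label{add}
|\Lambda_t(\theta)-t\Lambda(\theta)|\le\max_{s\le N}|\Lambda_{s+t}(\theta)-\Lambda_s(\theta)-\Lambda_t(\theta)|+n^{-2}.
\end{equation}
Call a profile $g$ \emph{normalized} if $g(y_0)=\theta y_0$, where $y_0\in\{0,1\}$ has the parity of its level. Then $\Lambda_{s+t}(\theta)-\Lambda_s(\theta)=\E P_tg(0)$, where $g$ is the normalized level $t$ profile of the evolution started from $f_\theta$ at level $s+t$.

\begin{lemma}\label{step}
Let $t\le n$ be even, $\varsigma\ge1$ and $1/n\le\vartheta\le\beta^{3/2}/4\ell$. Suppose that $\beta^2/\vartheta\le\varsigma$ and $tD(4\ell\vartheta)\lesssim\varsigma$. Then there is $S$ with $\ell^2\varsigma\le S\lesssim\varsigma$ such that \eqref{local} holds w.o.p.\ for $|\theta|\le\vartheta$, with $\rho=4S/\vartheta$. Moreover, with $w=\beta\sqrt{\varsigma/\vartheta}$, there is a number $c_t$ such that for $|\theta|\le\vartheta$,
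\begin{equation}\label{quad}
\Lambda_t(\theta)-t\Lambda(\theta)\lesssim\beta^{1/4}w,\qquad tD(\theta)-c_t\theta^2\lesssim w\big(\beta^{1/4}+(\theta w/\beta^2)^4\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose $S_*=\ell^C\varsigma\ge\ell^2\varsigma$ so large that $tD(4\ell\vartheta)\le S_*/10$ and every regular profile satisfies
\begin{equation}\label{reg}
|g(y)-g(x)-\theta(y-x)|\le10^{-3}(S_*+\vartheta|y-x|).
\end{equation}
This is possible because $\beta^2/\vartheta\le\varsigma$. Put $Y_s(\theta)=\log\sum_yZ_s(0,y)e^{\theta y}$, and consider the event
$$
\mathcal E(j,S)=\big\{|Y_s(\theta)-sv_n|\le S\text{ for all }s\le t,\ |\theta|\le j\vartheta\big\}.
$$
The event $\mathcal E(\lfloor4\ell\rfloor,n)$ is certain. We show that for $S\ge S_*$ and $1\le j\le4\ell$,
\begin{equation}\label{halve}
\PP\big(\mathcal E(j-1,S/2)^c\big)\le n^C\big(\PP(\mathcal E(j,S)^c)+e^{-c\ell^4}\big),
\end{equation}
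as long as the right side is negligible.

Fix $|\theta|\le(j-1)\vartheta$, put $\rho=4S/\vartheta$, and work on $\mathcal E(j,S)$. The probability vector $\nu(y)=Z_s(0,y)e^{\theta y-Y_s(\theta)}$ satisfies $\sum\nu(y)e^{\vartheta|y|}\le2e^{2S}$. Let $g$ be a regular normalized profile at level $s$. By \eqref{lin}, \eqref{reg} and Jensen's inequality,
\begin{equation}\label{two}
|P_sg(0)-Y_s(\theta)|\le S/100,\qquad Z_s(0,y)e^{g(y)}\le e^{P_sg(0)-S}\quad\text{for }|y|>\rho.
\end{equation}
The second bound does not need the normalization. In an evolution started from $f_\theta$ all profiles are regular w.o.p. So we may use this bound at every level in \eqref{exit}, and we find
\begin{equation}\label{conf}
0\le P_sg_s(0)-P^\rho_sg_s(0)\le e^{-S/4}.
\end{equation}

Let $x$ be an even site in $(2\rho,3\rho]$. The variables $P^\rho_sf_\theta(0)$ and $P_s^\rho f_\theta(x)-f_\theta(x)$ are independent and have the same law. Apply \eqref{conf} at $0$ and at $x$, and \eqref{reg} to $f_\theta$ and $P_sf_\theta$. Outside the exceptional events, the two variables differ by at most $S/30$. By symmetrization, each is within $S/30$ of its median, outside an event of at most twice that probability. All these variables have polynomially bounded second moments. So $|P_sf_\theta(0)-\Lambda_s(\theta)|\le S/10$ outside such events.

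The first bound in \eqref{two}, together with \eqref{add}, gives $|\Lambda_s(\theta)-s\Lambda(\theta)|\le S/10$. Also $0\le sD(\theta)\le S/10$. Altogether $|Y_s(\theta)-sv_n|\le S/3$. The function $Y_s$ is $n$-Lipschitz, so a union bound over $s$ and a grid of $\theta$ of mesh $1/n$ proves \eqref{halve}.

After at most $\log_2n<2\ell$ applications of \eqref{halve}, we find that $\mathcal E(2,S_*)$ holds w.o.p. Indeed, the accumulated factor is only $e^{C\ell^2}$. With $S=S_*$, this event and \eqref{reg}, \eqref{two}, \eqref{conf} give \eqref{local}.

For \eqref{quad}, use \eqref{conf} to replace $P_t$ by $P_t^\rho$ in $\Lambda_{s+t}-\Lambda_s$ and in $\Lambda_t$. By \eqref{lin}, given the noise, $P^\rho_tg(0)-g(0)$ is within $\tO(\beta)$ of a function $\Phi(g)$ of the kind in Proposition \ref{inv}(ii), with $L=2\rho$. Here $\beta\le\Delta\lesssim\beta^{1/4}w$. That proposition and \eqref{add} give the first bound.

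The function $\theta\mapsto\E P_t^\rho f_\theta(0)$ is even and uses only $f_\theta$ on $[-\rho,\rho]$. By the Cameron--Martin formula, its fourth derivative is
$$
(\sqrt\rho/\beta)^4\,\E\big[P_t^\rho f_\theta(0)\,(\mathcal N^4-6\mathcal N^2+3)\big],
$$
where $\mathcal N$ is $f_\theta(\rho)-f_\theta(-\rho)$, centred and normalized. We may subtract from $P_t^\rho f_\theta(0)$ the value for the linear profile $\theta y$, which is independent of $\mathcal N$. The difference is at most $\max_{|y|\le\rho}|f_\theta(y)-\theta y|$. So the fourth derivative is $O(\beta\sqrt\rho\,(\sqrt\rho/\beta)^4)$. Taylor's formula and the first bound give the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loc}]
Put $u=\beta^{1/64}$ and $\kappa(\theta)=2D(\theta)/\theta^2$. First apply Lemma \ref{step} with an even $t\sim u^{16}\beta^{-4}$, $\varsigma=1$ and $\vartheta=t^{-1/2}$. Its hypothesis holds by Lemma \ref{base}, and $w\asymp u^4$. For some number $c$, \eqref{quad} becomes
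$$
\beta^{-4}D(v\beta^2)-cv^2\lesssim u^4(1+v^4),\qquad0\le v\le1/u.
$$
Comparing with Lemma \ref{base} at $v=1/u$ gives $c=\frac12+\tO(u^2)$. Hence $\kappa=1+\tO(u^2)$ on $[u\beta^2,\beta^2/u]$. By Lemma \ref{base} the same holds on $[\beta^2/u,\beta^{3/2}]$.

Now let $t\in[\beta^{-4},n]$ be even, and suppose $\kappa(4\ell\vartheta_t)\le2$. Then Lemma \ref{step} applies with $\varsigma=\sigma_t$ and $\vartheta=\vartheta_t$, and $w=\sigma_t$. By \eqref{quad}, the oscillation of $\kappa$ on $[u\vartheta_t/2,2u\vartheta_t]$ is
$$
\tO(\beta^{1/4}u^{-2}+u^2)=\tO(u^2).
$$
Start with $t\sim\beta^{-4}$ and double $t$ repeatedly, ending at $t=n$. Each of these $O(\ell)$ intervals overlaps the range already covered, and that range contains the next point $4\ell\vartheta_t$. The errors add up to $\tO(u^2)=o(1)$, so the assumption $\kappa\le2$ is maintained.

We conclude that $\kappa=1+\tO(u^2)$ on $[u\vartheta_n,\beta^{3/2}]$. For smaller $|\theta|$, convexity gives $0\le D(\theta)\le u^2\vartheta_n^2$. This proves (i). Lemma \ref{step} now applies to every even $t\in[\beta^{-4},n]$ and gives (ii).
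\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} A. Adhikari and S. Chatterjee. An invariance principle for the 1D KPZ equation. arXiv:2208.02492.
\bibitem{Ag} P. Agarwal. Improved universality bounds for directed polymers in the intermediate disorder regime. arXiv:2509.21453.
\bibitem{AKQ} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014), 1212--1256.
\bibitem{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11 (2006), 1094--1132.
\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato. Comparison and anti-concentration bounds for maxima of Gaussian random vectors. \emph{Probab. Theory Related Fields} 162 (2015), 47--70.
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022), 201--285.
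\bibitem{EJS} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.
\bibitem{GQ} Y. Gu and J. Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465.
\bibitem{HQ} M. Hairer and J. Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6 (2018), e3.
\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986), 889--892.
\bibitem{KM} S. Karlin and J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9 (1959), 1141--1164.
\bibitem{KQ} A. Krishnan and J. Quastel. Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. \emph{Ann. Appl. Probab.} 28 (2018), 3736--3764.
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021), 115--203.
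\bibitem{NQR1} M. Nica, J. Quastel and D. Remenik. Solution of the Kolmogorov equation for TASEP. \emph{Ann. Probab.} 48 (2020), 2344--2358.
\bibitem{NQR2} M. Nica, J. Quastel and D. Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020), e63.
\bibitem{Pr} C. J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974), 233--241.
\bibitem{QR} J. Quastel and D. Remenik. KP governs random growth off a one dimensional substrate. arXiv:1908.10353.
\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023), 251--289.
\bibitem{Rains} E. M. Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.
\bibitem{Rang} G. Rang. From directed polymers in spatial-correlated environment to stochastic heat equations driven by fractional noise in $1+1$ dimensions. \emph{Stochastic Process. Appl.} 130 (2020), 3408--3444.
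\bibitem{Ran} J. Ransford. Universality of directed polymers in the intermediate disorder regime. \emph{Ann. Probab.} 53 (2025), 1019--1048.
\bibitem{V} B. Vir\'ag. The heat and the landscape I. arXiv:2008.07241.
\end{thebibliography}

\end{document}
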